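\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand\Z{\mathbb Z}
\newcommand\E{\operatorname{\mathbb E{}}}
\renewcommand\P{\operatorname{\mathbb P{}}}
\newcommand\var{\operatorname{var}}
\newcommand\cL{\mathcal L}
\newcommand\eps{\varepsilon}
\newcommand\dtv{d_{\mathrm{TV}}}
\newcommand\tmix{t_{\mathrm{mix}}}
\renewcommand\labelenumi{\textup{(\roman{enumi})}}

\begin{document}

\title[Concentration, mixing and cut-off]{Concentration, rapid mixing and cut-off without reversibility}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Markov chains, particle systems, concentration of measure, rapid mixing, cut-off}
\subjclass[2020]{60J27, 60K35, 60E15}

\begin{abstract}
We study translation-invariant, finite-range particle systems with positive rates on a discrete torus with $n$ sites. We assume neither reversibility nor weak interaction. For every attractive system in any dimension, and for every system in one dimension, we prove that mixing in time $O(\log n)$ is equivalent to dimension-free concentration of measure at all times. Either property forces a cut-off with bounded window. In the attractive case the cut-off is at time $(1+o(1))\log n/(2\gamma)$, where $\gamma$ is the rate at which a single spin forgets the initial state.
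\end{abstract}

\maketitle

\section{Introduction}

Three properties tend to appear together in large Markov chains with local moves. The chain mixes rapidly, its law is concentrated at all times, and its distance from equilibrium falls abruptly, in a cut-off. Luczak~\cite{L08} showed how to obtain concentration from a contracting coupling, and closed her paper with two problems. The first is to find conditions under which rapid mixing and long-term concentration are equivalent. The second is to decide whether these properties govern the occurrence of a cut-off.

The general results on the second problem require extra structure. Either the chain is reversible with respect to a known Gibbs measure, or it satisfies an infinitesimal condition, such as non-negative curvature or weak interaction. A typical particle system has neither feature. There is no formula for its stationary measure, and a small disturbance may grow for a long time before it fades.

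In this article we treat two large classes of lattice systems with positive rates: all attractive systems, and all one-dimensional systems. For these we solve the first problem, with concentration understood for functions whose discrete gradient has bounded Euclidean norm. We also prove that either property is sufficient for a cut-off, with a window of bounded size. For attractive systems we locate the cut-off. This extends to non-reversible dynamics the theorem of Lubetzky and Sly~\cite{LS13} on the Ising model on a torus.

The main step is a Poincar\'e inequality for the law of the chain at time $t$, uniform in $t$ and in the initial state. Pedrotti and Salez~\cite{PS26} recently proved that such an inequality implies a cut-off, and verified it under positive Bakry--\'Emery curvature. We derive it from rapid mixing itself.

The difficulty is that a change of one initial spin might be undetectable in every local window, and yet be recorded in some global feature of the configuration, such as a parity. We handle this by giving the observer more information, namely the whole history of the sites far from the change. The resulting likelihood ratios are local, and hence almost orthogonal. It remains to show that the extra information is useless. For attractive systems this follows from monotonicity. In one dimension we use the noise to build barriers that hidden information cannot cross.

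\section{Notation and definitions}\label{sec:not}

Fix a dimension $d\ge1$, a range $R\ge1$ and a set of spins $A=\{0,\dots,q-1\}$, where $q\ge2$. Let $B_r(i)$ be the ball of radius $r$ about the site $i$ in the supremum norm, and put $B_r=B_r(0)$. A \emph{system} is a family of probability measures $p(\cdot\mid\sigma)$ on $A$, indexed by $\sigma\in A^{B_R}$, such that
\[
\kappa:=\min_{a,\sigma}p(a\mid\sigma)>0 .
\]
Each site $i$ carries a Poisson clock of rate 1. When it rings, the spin at $i$ is replaced by a sample from $p(\cdot\mid\sigma)$, where $\sigma$ is the current configuration on $B_R(i)$. Up to a change of time unit, every translation-invariant, finite-range, single-site dynamics with positive rates has this form. The system is \emph{attractive} if $p(\cdot\mid\sigma)$ is stochastically increasing in $\sigma$.

Unless $\Z^d$ is mentioned, the process $(X_t)$ runs on the torus $(\Z/L\Z)^d$, where $L$ is sufficiently large. We put $n=L^d$, so that one unit of time contains about $n$ updates. We write $P_t$ for the semigroup, $\pi$ for the stationary measure, and $\P_x,\E_x,\var_x$ when $X_0=x$. The constants $c,C>0$ may change from line to line, and never depend on $L$, $t$ or $x$.

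Let
\[
t_x(\eps)=\inf\{t:\dtv(\delta_xP_t,\pi)\le\eps\},\qquad \tmix(\eps)=\max_xt_x(\eps),
\]
and write $\tmix=\tmix(1/4)$ and $d_L(t)=\max_x\dtv(\delta_xP_t,\pi)$.

\begin{definition}
The system has a \emph{cut-off with bounded window} if, as $L\to\infty$, we have $\tmix\to\infty$ and $\tmix(\eps)-\tmix(1-\eps)=O(1)$ for each $\eps\in(0,1/2)$.
\end{definition}

A \emph{move} is a pair $m=(i,b)$ with $1\le b<q$. It takes $x$ to the state $x^m$ obtained by adding $b$ modulo $q$ to the spin at $i$. Moves commute, and the rate $c_m(x)$ of each move lies in $[\kappa,1]$. Put $\nabla_mf(x)=f(x^m)-f(x)$ and
\[
\cL f=\sum_mc_m\nabla_mf,\qquad \Gamma f=\sum_mc_m(\nabla_mf)^2,\qquad |\nabla f|^2=\sum_m(\nabla_mf)^2 .
\]
Then $\cL$ is the generator, $\kappa|\nabla f|^2\le\Gamma f\le|\nabla f|^2$, and
\begin{equation}\label{eq:var}
\frac{d}{ds}\var_x\big(P_{t-s}f(X_s)\big)=\E_x\big[\Gamma(P_{t-s}f)(X_s)\big],\qquad 0\le s\le t.
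\end{equation}

\begin{definition}\label{def:conc}
The system has \emph{long-term concentration} if there is a constant $u$ such that
\[
\P_x\big(|f(X_t)-\E_xf(X_t)|\ge u\big)\le 1/2
\]
for all large $L$, all $x$ and $t$, and all $f$ with $|\nabla f|\le1$ everywhere.
\end{definition}

This asks very little of the tails, but it concerns more functions than the notion in~\cite{L08}. There $f$ is 1-Lipschitz in the Hamming distance, which implies $|\nabla f|\le\sqrt{qn}$.

We use the usual graphical construction; see~\cite{Lig}. Each ring has an independent uniform mark $U\in[0,1]$, and the new spin is the $U$-quantile of $p(\cdot\mid\sigma)$. The rings and their marks form the \emph{noise}. A ring with $U\le\kappa$ is a \emph{reset}: it produces the spin 0 whatever the configuration. Using the same noise for all initial states gives the \emph{grand coupling}, which preserves order if the system is attractive.

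A \emph{path} from $i_0$ to $i_k$ is a sequence of sites $i_0,\dots,i_k$, with consecutive distances at most $R$, such that $i_1,\dots,i_k$ ring at increasing times. Suppose that two runs have the same initial spins and the same noise outside a set $S$. They can then differ at a site $j$ only if a path leads from $S$ to $j$ using rings outside $S$.

In a time interval of length $t$, the expected number of $k$-step paths from, or to, a given site is at most $((2R+1)^dt)^k/k!$. Hence there is an integer $v\ge2$ such that, for $r\ge vt$,
\begin{equation}\label{eq:speed}
\P\big(\text{in time $t$ a path joins $i$ and a site at distance}\ge r\big)\le e^{-r},
\end{equation}
where the path may run in either direction. In particular, the process in a fixed space-time window converges to that on $\Z^d$ as $L\to\infty$, uniformly in the initial state.

For a site $i$, consider the \emph{observation}
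\[
O_{t,D}=\Big(X_t,\ \big(X_s(j):s\le t,\ j\notin B_D(i)\big)\Big).
\]
Let $\delta_L(t,D)$ be the maximum, over states $x$ and moves $m=(i,b)$, of the total variation distance between the laws of $O_{t,D}$ under $\P_x$ and $\P_{x^m}$. It is non-increasing in $D$ and, by the Markov property, in $t$.

\begin{definition}\label{def:forget}
The system \emph{forgets locally} if there are arbitrarily large $t$ such that $\limsup_{L\to\infty}\delta_L(t,D)<t^{-d-1}$ for some $D=D(t)$.
\end{definition}

No bound on $D(t)$ is required.

Finally, for an attractive system, let $X^+$ and $X^-$ be the copies in the grand coupling started from the largest and smallest states. Define
\[
\theta(t)=\P\big(X^+_t(0)\ne X^-_t(0)\big)\quad\text{on }\Z^d,
\]
and let $\theta_L(t)$ be the same probability on the torus.

\section{Examples and earlier results}

\subsection{Glauber dynamics}

The heat-bath dynamics of a finite-range Gibbs measure without hard constraints is a reversible system. Levin, Luczak and Peres~\cite{LLP} proved a cut-off for the high-temperature mean-field Ising model. They also recorded Peres's conjecture that rapid mixing implies a cut-off for the Ising model on transitive graphs.

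On tori, Lubetzky and Sly~\cite{LS13} proved a cut-off at time $\log n/(2\lambda_\infty)$ under strong spatial mixing, where $\lambda_\infty$ is the spectral gap on $\Z^d$. They extended this to other monotone spin systems in~\cite{LS14}. These proofs use the logarithmic Sobolev inequality for the Gibbs measure. Information percolation gives a bounded window for the Ising model~\cite{LS16}; see~\cite{YS} for recent work on the Potts model. The curvature criteria of~\cite{S24,PS25,PS26} apply to general chains, but for spin systems curvature is a restriction on the strength of the interaction.

\subsection{Non-reversible systems}

Cox, Peres and Steif~\cite{CPS} proved a cut-off for the noisy voter model, using its duality with coalescing random walks. Most rules have no such tractable dual.

A standard example is the continuous-time version of Toom's rule~\cite{Toom}, with $d=2$ and $A=\{0,1\}$. With probability $1-\eps$ a site copies the majority among itself and its northern and eastern neighbours, and otherwise it tosses a coin. Other examples are majority-vote models, and mixtures of ferromagnetic heat-bath rules at different temperatures. All of these are attractive. Our results apply to each of them at every parameter value for which $\theta(t)$ decays exponentially.

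In one dimension we allow arbitrary rules. Some mixing hypothesis is needed even there, since G\'acs~\cite{Gacs} constructed non-ergodic one-dimensional systems with positive rates.

\section{Main results and a general criterion}\label{sec:main}

\begin{theorem}\label{thm:main}
Suppose that the system is attractive, or that $d=1$. The following are equivalent.
\begin{enumerate}
\item $\tmix=O(\log n)$.
\item $\tmix=O((\log n)^a)$ for some $a$.
\item The system has long-term concentration.
\item There is a constant $C$ such that, for all large $L$ and all $x$, $t$ and $f$,
\begin{equation}\label{eq:poincare}
\var_xf(X_t)\le C\,\E_x|\nabla f|^2(X_t).
\end{equation}
\end{enumerate}
If they hold, then the system has a cut-off with bounded window, and all the conclusions of Theorem~\ref{thm:criterion} below are valid.
\end{theorem}

\begin{theorem}\label{thm:location}
For an attractive system, the limit $\gamma=-\lim_{t\to\infty}t^{-1}\log\theta(t)$ exists. The conditions of Theorem~\ref{thm:main} hold if and only if $\gamma>0$. In that case, for every $\eps\in(0,1)$,
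\[
\tmix(\eps)=(1+o(1))\frac{\log n}{2\gamma}.
\]
\end{theorem}

Both results rest on the next theorem, which holds for every system in every dimension.

\begin{theorem}\label{thm:criterion}
Suppose that the system forgets locally. Then the following hold for all large $L$, all $x$ and all $t\ge0$.
\begin{enumerate}
\item $d_L(t)\le Cne^{-ct}$.
\item Inequality~\eqref{eq:poincare} holds for all $f$.
\item If $f$ is 1-Lipschitz in the Hamming distance, then for all $u>0$,
\[
\P_x\big(|f(X_t)-\E_xf(X_t)|\ge u\big)\le2e^{-cu^2/n}.
\]
\item $t_x(\eps)-t_x(1-\eps)\le C\log(1/\eps)$ for $0<\eps\le1/2$.
\end{enumerate}
Letting $t\to\infty$ gives \textup{(ii)} and \textup{(iii)} in equilibrium.
\end{theorem}

We prove Theorem~\ref{thm:criterion} in this section, after four lemmas. The first is a doubling argument of the kind used by Holley~\cite{Hol} for attractive systems.

\begin{lemma}\label{lem:double}
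If the system forgets locally, then $\delta_L(t,t^3)\le Ce^{-ct}$ for all large $L$ and all $t$.
\end{lemma}

\begin{proof}
We first show that, for $t\ge1$ and $D\ge vt$,
\begin{equation}\label{eq:rec}
\delta_L(2t,D+vt)\le(3vt)^d\delta_L(t,D)^2+e^{-vt}.
\end{equation}
Let $Q,Q'$ be the laws of $O_{t,D}$ from $x$ and $x^m$, where $m=(i,b)$. Let $\Pi$ be the map that deletes from an observation the final spins in $B_{vt}(i)$. By~\eqref{eq:speed}, the images of $Q$ and $Q'$ under $\Pi$ are at distance at most $e^{-vt}$.

The measures $Q-Q\wedge Q'$ and $Q'-Q\wedge Q'$ have equal mass, at most $\delta_L(t,D)$, and their difference is $Q-Q'$. They can therefore be coupled so that the images under $\Pi$ agree outside a set of mass $e^{-vt}$. Adding the common part $Q\wedge Q'$ gives a coupling of $Q$ and $Q'$. Under it the observations differ with probability at most $\delta_L(t,D)$, and their images differ with probability at most $e^{-vt}$.

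If the observations differ but their images agree, then the two states at time $t$ are joined by at most $(3vt)^d$ moves at sites $j\in B_{vt}(i)$. For these sites $B_D(j)\subseteq B_{D+vt}(i)$. So the laws of the observations over $[t,2t]$ are within $(3vt)^d\delta_L(t,D)$ of each other. This proves~\eqref{eq:rec}.

Take a large time $t_0$ and a radius $D_0$ as in Definition~\ref{def:forget}. Put $t_k=2^kt_0$ and $y_k=2(6vt_k)^d\delta_L(t_k,D_0+vt_k)$. Then $y_0\le e^{-1}$ for large $L$, and~\eqref{eq:rec} gives
\[
y_{k+1}\le\tfrac12y_k^2+2(12vt_k)^de^{-vt_k}\le\tfrac12y_k^2+\tfrac12e^{-2t_k/t_0}.
\]
By induction $y_k\le e^{-t_k/t_0}$. The monotonicity of $\delta_L$ completes the proof.
\end{proof}

The next three lemmas hold for every system.

\begin{lemma}\label{lem:lr}
Let $y,y'$ be states that agree outside a set $S$. There is a function $G\ge0$ of the history during $[0,1]$ of the sites within distance $2R$ of $S$, such that
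\[
\E_{y'}F=\E_y[GF]
\]
for every bounded function $F$ of the history that does not depend on its restriction to $S\times[0,1)$. Each moment $\E_yG^k$ is bounded in terms of $k$, $|S|$ and the system.
\end{lemma}

\begin{proof}
Describe the history of a site by its initial spin, its ordered jump times and its moves. Use Lebesgue measure for the times and counting measure for the moves; over $[0,1]$ this has total mass $e^{q-1}$. A history $\omega$ of the whole chain has density $w=\prod_jw_j$, where
\begin{equation}\label{eq:density}
w_j(\omega)=\exp\Big(-\int\sum_bc_{(j,b)}(\omega_s)\,ds\Big)\prod_{\text{jumps }(s,m)\text{ at }j}c_m(\omega_{s-}).
\end{equation}
The factor $w_j$ depends only on the history in $B_R(j)$. Over $[0,1]$ it lies between $e^{-1}\kappa^{N_j}$ and 1, where $N_j$ is the number of jumps at $j$.

Sample a history on $[0,1]$ from $y'$, and alter it on $S$ as follows. Each $j\in S$ starts at $y_j$. If its spin at time 1 is to be different, it jumps there at an independent uniform time; otherwise it does not jump. The altered history has density
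\[
G(\omega)=\mathbf 1\{N_j\le1\text{ for all }j\in S\}\int\frac{w(\zeta,\omega|_{S^c})}{w(\omega)}\,d\zeta
\]
with respect to $\P_y$. Here $\zeta$ runs over the histories on $S$ from $y'|_S$ to $\omega_1|_S$.

The factors $w_j$ with $j$ at distance more than $R$ from $S$ cancel. So $G$ has the stated locality, and $G\le C^{|S|}\kappa^{-N}$, where $N$ is the Poisson number of rings within distance $R$ of $S$. The alteration preserves the state at time 1, so the Markov property deals with later times.
\end{proof}

For $t\ge1$, a state $x$ and a move $m=(i,b)$, let $Q,Q'$ be the laws of $O_{t,t^3}$ from $x$ and $x^m$. By Lemma~\ref{lem:lr},
\begin{equation}\label{eq:g}
g_m:=\frac{dQ'}{dQ}(O_{t,t^3})-1=\E_x[G-1\mid O_{t,t^3}].
\end{equation}
Thus $\E_xg_m=0$, and each moment of $g_m$ is bounded by a constant. Put
\[
\beta(t)^2=\max_{x,m}\E_xg_m^2 .
\]
The point of the following bound is that it does not grow with $n$, although its left side is a sum over all moves.

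\begin{lemma}\label{lem:gram}
There is a constant $T_0$ such that, for $t\ge T_0$ and all $x$ and $f$,
\[
|\nabla P_tf|^2(x)\le b(t)\var_xf(X_t),\qquad b(t):=Ct^{3d}\beta(t)^2+e^{-t^2}.
\]
\end{lemma}

\begin{proof}
Since $X_t$ is part of every observation,
\[
\nabla_mP_tf(x)=\E_x\big[(f(X_t)-\E_xf(X_t))\,g_m\big].
\]
The sum of the squares of these numbers is at most $\var_xf(X_t)$ times the operator norm of the matrix $(\E_xg_mg_{m'})$. It suffices to bound $\sum_{m'}|\E_xg_mg_{m'}|$ by $b(t)$ for each $m$.

Let $m=(i,b)$ and $D=t^3$. By~\eqref{eq:density}, given the history outside $B_D(i)$, the history inside has density proportional to $\prod_{j\in B_{D+R}(i)}w_j$. Hence, by~\eqref{eq:g}, $g_m$ is a function of the history in $B_{D+2R}(i)$ during $[0,t]$.

The moves $m'$ at distance less than $6t^3$ from $i$ contribute at most $Ct^{3d}\beta(t)^2$. Now let $m'$ be at distance $r\ge6t^3$. Let $E_m$ be the event that no path enters $B_{D+2R}(i)$ from outside $B_{D+2R+r/4}(i)$. Then $g_m\mathbf 1_{E_m}$ is a function of the noise in the larger ball, and $\P(E_m^c)\le Ct^{3d}e^{-r/4}$. The larger balls for $m$ and $m'$ are disjoint, so $g_m\mathbf 1_{E_m}$ and $g_{m'}\mathbf 1_{E_{m'}}$ are independent. Since $g_m,g_{m'}$ have mean zero and bounded fourth moments,
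\[
|\E_xg_mg_{m'}|\le C(t^{3d}e^{-r/4})^{1/4}.
\]
These terms sum to at most $e^{-t^2}$ when $t$ is large.
\end{proof}

For bounded times we use a crude form of the Bakry--\'Emery calculation~\cite{BE}.

\begin{lemma}\label{lem:short}
There is a constant $K$ such that $|\nabla P_tf|^2\le e^{Kt}P_t|\nabla f|^2$ for all $t$ and $f$.
\end{lemma}

\begin{proof}
Because moves commute,
\begin{multline*}
\cL|\nabla h|^2-2\sum_m\nabla_mh\,\nabla_m\cL h
=\sum_{m,m'}c_{m'}(\nabla_m\nabla_{m'}h)^2\\
-2\sum_{m,m'}\nabla_mh\,\nabla_mc_{m'}\,\big(\nabla_{m'}h+\nabla_m\nabla_{m'}h\big).
\end{multline*}
Here $|\nabla_mc_{m'}|\le1$, and it vanishes unless the two moves are within distance $R$. Using $c_{m'}\ge\kappa$ and $2|ab|\le a^2/\kappa+\kappa b^2$, we see that the right side is at least $-K|\nabla h|^2$. So $\Phi(s)=P_s|\nabla P_{t-s}f|^2$ satisfies $\Phi'\ge-K\Phi$, and $\Phi(0)\le e^{Kt}\Phi(t)$.
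\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
(i) By Lemma~\ref{lem:double},
\begin{equation}\label{eq:onemove}
\dtv(\delta_xP_t,\delta_{x^m}P_t)\le Ce^{-ct},
\end{equation}
and any two states are joined by at most $n$ moves.

(ii) By Lemma~\ref{lem:double} and the Cauchy--Schwarz inequality,
\[
\E_xg_m^2\le(\E_x|g_m|)^{1/2}(\E_x|g_m|^3)^{1/2}\le Ce^{-ct}.
\]
We may therefore fix $T\ge T_0$, independent of $L$, with $\int_T^\infty b(r)\,dr\le1/2$. By~\eqref{eq:var},
\[
\var_xf(X_t)\le\int_0^t\E_x|\nabla P_rf|^2(X_{t-r})\,dr .
\]
For $r\le T$ the integrand is at most $e^{KT}\E_x|\nabla f|^2(X_t)$, by Lemma~\ref{lem:short}. For $r>T$, Lemma~\ref{lem:gram} bounds it by
\[
b(r)\E_x\var(f(X_t)\mid X_{t-r})\le b(r)\var_xf(X_t).
\]
Moving this contribution to the left gives~\eqref{eq:poincare} with constant $2Te^{KT}$.

(iii) Let $f_r$ be obtained from $f$ by setting the spins in $B_r(i)$ to 0. Then $|f-f_r|\le|B_r|$. Also $f_r-f_{r+1}$ is bounded by $|B_{r+1}|$ and depends only on spins outside $B_r(i)$. Take $r_0=\lceil vt\rceil$. By~\eqref{eq:onemove} and~\eqref{eq:speed}, for a move $m$ at $i$,
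\[
|\nabla_mP_tf|\le C|B_{r_0}|e^{-ct}+2\sum_{r\ge r_0}|B_{r+1}|e^{-r}\le Ce^{-ct}.
\]
We finish by the martingale method of~\cite{L08}. The martingale $P_{t-s}f(X_s)$ has jumps at most $C$ and predictable quadratic variation at most $Cn$. Bernstein's inequality for martingales~\cite[Appendix B]{SW} bounds the probability in (iii) by $2\exp(-u^2/(2Cn+2Cu))$. Only $u\le n$ needs to be considered, and (iii) follows.

(iv) This step is due to Pedrotti and Salez~\cite{PS26}, and we include the short argument. By~\eqref{eq:var} and~\eqref{eq:poincare}, there is a constant $\lambda>0$ such that
\begin{equation}\label{eq:contract}
\var_x\big(P_rf(X_s)\big)\le e^{-\lambda r}\var_xf(X_{s+r}).
\end{equation}
The same holds in equilibrium. Let $s=t_x(1-\eps)$ and $\mu=\delta_xP_s$, so that $\nu=\mu\wedge\pi$ has mass at least $\eps$. For $0\le f\le1$ and $h=P_rf$,
\[
\sqrt\eps\,|\mu(h)-\pi(h)|\le\|h-\mu(h)\|_{L^2(\nu)}+\|h-\pi(h)\|_{L^2(\nu)}\le e^{-\lambda r/2}.
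\]
Taking $r=(3/\lambda)\log(1/\eps)$ gives $\dtv(\delta_xP_{s+r},\pi)\le\eps$.
\end{proof}

\section{Attractive and one-dimensional systems}

\subsection{A common consequence of mixing and concentration}

Consider the following property of the process on $\Z^d$.

\medskip
\noindent\textbf{(E)}\enspace There is an $\alpha\in(0,1)$ such that, for all large $t$ and any two initial states, the laws of $X_t$ restricted to $B_{\exp(t^\alpha)}$ are within $\exp(-t^\alpha)$ in total variation.
\medskip

\begin{lemma}\label{lem:E}
For any system, each of conditions \textup{(ii)} and \textup{(iii)} of Theorem~\ref{thm:main} implies \textup{(E)}.
\end{lemma}

\begin{proof}
Assume (ii), with $a\ge1$. Put $\alpha=1/(2a+2)$, $r=\exp(t^\alpha)$ and $L=\lceil5r\rceil$. On this torus $t/\tmix\ge\sqrt t$ for large $t$, so any two laws at time $t$ are within $2^{-\lfloor\sqrt t\rfloor}$ of each other. By~\eqref{eq:speed}, the laws on $B_r$ for the torus and for $\Z^d$ differ by at most $|B_r|e^{-r}$ when the initial states agree on $B_{2r}$. This gives (E).

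Now assume (iii). Dimension-free concentration yields a Poincar\'e inequality through the central limit theorem; compare~\cite{GRS}. Here the independent copies needed for that argument are supplied by distant parts of one torus.

Fix $t$, a state $x$ on $\Z^d$ and a function $g$ of the spins in a finite window. Put
\[
\sigma^2=\var_xg(X_t),\qquad \tau=\E_x|\nabla g|^2(X_t).
\]
Fix $N$, and place $N$ disjoint translates of $x|_{B_r}$ on a large torus. As $r\to\infty$, the $N$ translated windows at time $t$ converge in law to independent copies of the original one. So, under this product measure,
\begin{equation}\label{eq:product}
\P\big(|F-\E F|>u\sup|\nabla F|\big)\le1/2
\end{equation}
for every function $F$ of the $N$ windows.

Let $g_j$ be $g$ evaluated on the $j$th window, and put
\[
Z=N^{-1/2}\sum_j(g_j-\E g_j),\qquad Y=N^{-1}\sum_j|\nabla g_j|^2=|\nabla Z|^2.
\]
Fix $\eta>0$ and let $\ell=\sqrt{\tau+3\eta}$. Let $\chi$ be a Lipschitz function with values in $[0,1]$, equal to 1 below $\tau+\eta$ and to 0 above $\tau+2\eta$. Let $\psi$ be truncation to $[-u\ell-1,u\ell+1]$, and take $F=\chi(Y)\psi(Z)$.

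Only $O(N)$ moves affect $Y$, and each changes it by $O(1/N)$. Hence
\[
|\nabla F|\le\chi(Y)\sqrt Y+O(N^{-1/2})\le\ell
\]
for large $N$. As $N\to\infty$, $F$ converges in law to $\psi(\sigma W)$ with $W$ standard normal, and $\E F\to0$. By~\eqref{eq:product}, $\P(\sigma|W|>u\ell)\le1/2$, so $\sigma\le2u\ell$. Letting $\eta\to0$ gives $\sigma^2\le4u^2\tau$.

Thus~\eqref{eq:poincare} holds on $\Z^d$ for local functions. It extends by approximation to $P_sf$ with $f$ local, because $\sum_m\sup|\nabla_mP_sf|<\infty$. Identity~\eqref{eq:var} is also valid for such functions~\cite[Chapter I]{Lig}. So~\eqref{eq:contract} holds on $\Z^d$ for local $f$.

Lemma~\ref{lem:lr} gives $(\nabla_mP_1h(x))^2\le C\var_xh(X_1)$ on tori, and so also on $\Z^d$ by passing to the limit. Take $h=P_{t-1}f$, where $0\le f\le1$ and $f$ depends on the spins in $B_r$. By~\eqref{eq:contract}, $|\nabla_mP_tf|\le Ce^{-ct}$. If $r\ge vt$, it follows that for all $x,y$,
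\[
|P_tf(x)-P_tf(y)|\le C|B_{2r}|e^{-ct}+|B_r|e^{-r}.
\]
This gives (E) with $\alpha=1/2$.
\end{proof}

\subsection{Local forgetting}

\begin{lemma}\label{lem:attr}
An attractive system satisfying \textup{(E)} forgets locally.
\end{lemma}

\begin{proof}
We have $\theta(t)\le\E[X_t^+(0)-X_t^-(0)]\le qe^{-t^\alpha}$ for large $t$. In the grand coupling every copy lies between $X^-$ and $X^+$. By~\eqref{eq:speed},
\[
\delta_L(t,vt)\le e^{-vt}+|B_{vt}|\theta_L(t),
\]
and $\theta_L(t)\to\theta(t)$ as $L\to\infty$.
\end{proof}

Without monotonicity the grand coupling need not coalesce quickly, and we argue differently. We would like to erase a stretch of length of order $t$ on each side of the origin, since that would separate the centre from the observed histories. The noise does this only with probability $e^{-Ct}$, which is too small. However, it is enough to erase two very short intervals at the ends of the stretch. By (E), the spins between them are then almost independent of everything else that is observed.

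\begin{lemma}\label{lem:oned}
A one-dimensional system satisfying \textup{(E)} forgets locally.
\end{lemma}

\begin{proof}
Let $t$ be a large integer, and put
\[
s=\lceil(20\log t)^{1/\alpha}\rceil,\qquad D=\exp(t^{\alpha/2}).
\]
Note that $e^{-vs}\le e^{-s^\alpha}\le t^{-20}$. We show that $\limsup_L\delta_L(t+1,D)\le Ct^{-19}$. We may assume that the move is at the origin.

Call an interval $J$ \emph{wiped} if, during $(t,t+1]$, every site of $J$ rings and every ring within distance $R$ of $J$ is a reset. In that case $X_t|_J$ has no effect on $X_{t+1}$, or on the history outside $J$ during $(t,t+1]$. A \emph{barrier} consists of an interval of length $3vt$, its \emph{middle}, together with a wiped interval of length $3vs$ on each side.

A given position holds a barrier with probability at least $e^{-Cs}$, and well-separated positions are independent. Since $s$ is of the order of a power of $\log t$, each of $[1,D]$ and $[-D,-1]$ contains a barrier with probability at least $1-t^{-20}$.

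Condition on the noise in $(t,t+1]$, which is independent of the past, and fix one barrier on each side. Define
\begin{itemize}
\item $Z_+$ and $Z_-$ to be $X_t$ restricted to the two middles;
\item $Z_0$ to be $X_t$ restricted to the arc between the barriers that contains the origin;
\item $Z_\infty$ to be the history during $[0,t]$ of the other arc between the barriers.
\end{itemize}
Then $O_{t+1,D}$ is a function of $(Z_0,Z_+,Z_-,Z_\infty)$, and this function does not depend on the initial state. We claim that, for every initial state, the joint law of these four variables is within $Ct^{-19}$ of the product of its marginals.

Let $M$ be the set of sites within distance $vs$ of the right-hand middle. Recompute $Z_+$ after deleting all rings outside $M$ during $(t-s,t]$. Recompute $(Z_0,Z_-,Z_\infty)$ after deleting all rings inside $M$ during $(t-s,t]$. The latter variables live at distance at least $2vs$ from $M$. So, by~\eqref{eq:speed}, the recomputed values all equal the true ones except with probability $Cte^{-vs}$.

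Given the history up to time $t-s$, the two recomputed objects use disjoint noise, and so are independent. Now apply (E) at time $s$, which covers the middle because $\exp(s^\alpha)\ge t^{20}$. Together with~\eqref{eq:speed}, it shows that the conditional law of the recomputed $Z_+$ is within $Ct^{-19}$ of one fixed law, whatever the history. Hence $Z_+$ is independent of $(Z_0,Z_-,Z_\infty)$ up to an error $Ct^{-19}$ in total variation. The same argument applies to $Z_-$.

Finally, delete all rings during $[0,t]$ in the central third of each middle. This makes $Z_0$ and $Z_\infty$ independent, and it changes them with probability at most $Cte^{-vt}$. The claim follows.

It remains to compare the marginals for two initial states that differ at the origin. Those of $Z_\infty$ are within $e^{-vt}$ of each other, by~\eqref{eq:speed}. The variables $Z_0,Z_+,Z_-$ are functions of $X_t|_{B_D}$. By (E), their laws change by at most $e^{-t^\alpha}+o(1)$ as $L\to\infty$. Averaging over the noise in $(t,t+1]$ completes the proof.
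\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Clearly (i) implies (ii), and (iv) implies (iii) by Chebyshev's inequality. By Lemmas~\ref{lem:E}--\ref{lem:oned}, each of (ii) and (iii) implies that the system forgets locally. Theorem~\ref{thm:criterion} then gives (i) and (iv). It also gives $\tmix(\eps)-\tmix(1-\eps)=O(1)$.

It remains to show that $\tmix\to\infty$. Let $f(x)=x_0$. We claim that $P_tf$ is non-constant on $\Z^d$ for every $t$. For an attractive system this holds because $\theta(t)\ge e^{-t}$, the probability that the origin does not ring.

For $d=1$ we use analyticity, by a count familiar from quantum spin chains~\cite{Araki}. Write $\cL=\sum_i\cL_i$, where $\|\cL_ih\|_\infty\le2\|h\|_\infty$. If $h$ depends on an interval $I$, then $\cL_ih=0$ for $i\notin I$. At most $2R$ choices of $i\in I$ enlarge the interval, each by at most $2R$ sites. Sorting the terms of $\cL^kf$ by the number $j$ of enlargements gives, for all $z>0$,
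\[
\sum_k\frac{z^k}{k!}\|\cL^kf\|_\infty\le q\sum_j\frac{(4Rz)^j}{j!}e^{2z(1+2Rj)}<\infty .
\]
So $t\mapsto P_tf(x)$ is entire. If $P_tf$ were constant, the same would hold at all later times, and then at time 0 by analyticity. This proves the claim.

Fix $t$, and choose $x,y$ with $P_tf(x)\ne P_tf(y)$. For a large fixed $r$, fill as much of the torus as possible with disjoint translates of $x|_{B_r}$, or of $y|_{B_r}$. Let $F$ be the sum of the spins at their centres. The two means of $F(X_t)$ differ by at least $cn$. By~\eqref{eq:poincare}, the variance of $F$ is at most $Cn$ under both laws and under $\pi$. Chebyshev's inequality gives $d_L(t)\to1$.
\end{proof}

\subsection{The location of the cut-off}

In this subsection the system is attractive. Suppose that $X^+$ and $X^-$ differ at the origin at time $t+s$. Then they differ at some site $j$ at time $t$, and a path leads from $j$ to the origin during $(t,t+s]$. Moreover, the extreme copies restarted at time $t$ differ at the origin at time $t+s$. The last two events are independent of the past. Hence, for $s\ge1$,
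\begin{equation}\label{eq:sub}
\theta(t+s)\le\theta(t)\Big(|B_{vs}|\theta(s)+\sum_{|j|>vs}e^{-|j|}\Big)\le Cs^d\theta(s)\theta(t),
\end{equation}
where we used $\theta(s)\ge e^{-s}$ and $v\ge2$. Iterating gives
\[
\limsup_{t\to\infty}t^{-1}\log\theta(t)\le s^{-1}\log\big(Cs^d\theta(s)\big)
\]
for every $s\ge1$. So $\gamma$ exists, and $0\le\gamma\le1$.

If (E) holds, then $Cs^d\theta(s)<1$ for large $s$, and so $\gamma>0$. Conversely, $\gamma>0$ implies (E) by a union bound. This proves the first two assertions of Theorem~\ref{thm:location}. From now on we assume $\gamma>0$.

The coupling shows that $\E_x|g_m|$ decays at rate at least $\gamma$. To obtain the factor 2 in $\log n/(2\gamma)$, we need the same rate for $\beta(t)$, which is an $L^2$ norm. The next lemma provides the link. Its error term is much smaller than the probability of non-coalescence, because we wait only until boundedly many disagreements remain.

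\begin{lemma}\label{lem:harnack}
Fix $\eta\in(0,1)$, and let $t$ and $L$ be large. Let $Q_y$ be the law under $\P_y$ of the observation $O_{\eta t,t^3}$ centred at $i$. If $y,y'$ agree outside $B_{3t^2}(i)$, then
\[
Q_{y'}=h\,Q_y+\rho,
\]
where $h\ge0$, $\|h\|_{L^2(Q_y)}\le C_\eta$, and $\rho$ is a positive measure of mass at most $e^{-10t}$.
\end{lemma}

\begin{proof}
Use the grand coupling. For a time interval of length $T$, let $W_j$ count the sites that are reached by a path from $j$ and at which the restarted extreme copies finally differ. As in~\eqref{eq:sub}, we can fix $T$ so that $\E W_j\le1/8$ for large $L$. By~\eqref{eq:speed}, all moments of $W_j$ are bounded. If two copies differ on a set $S$ at the start of the interval, then they differ at no more than $\sum_{j\in S}W_j$ sites at its end.

We claim that, for every $k\ge1$, there is an $M$ such that
\begin{equation}\label{eq:moment}
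\Big\|\sum_{j\in S}W_j\Big\|_k\le|S|/2\qquad\text{whenever }|S|>M.
\end{equation}
Let $W_j'$ equal $W_j$ if no path from $j$ leaves $B_r(j)$ and no path enters $B_r(j)$ from outside $B_{2r}(j)$; otherwise let $W_j'=0$. For a large fixed $r$ we have $\|W_j-W_j'\|_k\le1/4$. The variables $W_j'$ are bounded and finitely dependent. Their average over $S$ has mean at most $1/8$ and variance $O(1/|S|)$, so its $L^k$ norm is at most $1/4$ for large $|S|$. This proves~\eqref{eq:moment}.

Let $\tau$ be the first multiple of $T$ at which the copies from $y$ and $y'$ differ at no more than $M$ sites. Applying~\eqref{eq:moment} on successive intervals gives
\[
\P(\tau>\eta t/2)\le|B_{3t^2}|^k\,2^{-k\lfloor\eta t/(2T)\rfloor}\le e^{-11t}
\]
for large $t$, provided that $k$ was chosen large in terms of $\eta$.

Let $E$ be the event that $\tau\le\eta t/2$ and that the copies agree outside $B_{t^3}(i)$ throughout $[0,\tau]$. By~\eqref{eq:speed}, $\P(E^c)\le e^{-10t}$. On $E$, apply Lemma~\ref{lem:lr} at the stopping time $\tau$, with $S$ the set of disagreements. For the two observations $O,O'$ and any bounded $F$, this gives
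\[
\E[\mathbf 1_EF(O')]=\E[\mathbf 1_EG\,F(O)],
\]
where $\E[\mathbf 1_EG^2]$ is bounded in terms of $M$. Take $h=\E[\mathbf 1_EG\mid O]$ and $\rho=\P(E^c,\ O'\in\cdot\,)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:location}]
Only the formula for $\tmix(\eps)$ remains. Fix $\eta\in(0,1/2)$. All times below are of order $\log n$, so $\theta_L(t)=\theta(t)+O(e^{-L/3})=e^{-\gamma t+o(t)}$.

For the lower bound, take $t=(1-\eta)\log n/(2\gamma)$ and $F(x)=\sum_ix_i$. Then
\[
\E F(X_t^+)-\E F(X_t^-)\ge n\theta_L(t)=n^{(1+\eta)/2+o(1)}.
\]
The variance of $F$ is $O(n)$ under both laws and under $\pi$. Hence $d_L(t)\to1$.

For the upper bound, take $t=(1+2\eta)\log n/(2\gamma)$ and $t_0=(1-\eta)t$. We first estimate $\beta(t)$. Fix $x$ and $m=(i,b)$, and let $Q,Q'$ and $g=g_m$ be as in~\eqref{eq:g}. Run the grand coupling from $x$ and $x^m$, with observations $O$ and $O'$.

Let $H$ be the event that the two copies would differ at time $t_0$ if all rings outside $B_{2t^2}(i)$ were deleted. It depends only on the noise in $B_{2t^2}(i)\times[0,t_0]$. Except with probability $e^{-10t}$, no path from $i$ leaves $B_{t^2}(i)$, and no path enters that ball from outside $B_{2t^2}(i)$. In that case $H$ occurs exactly when the true copies differ at time $t_0$. Therefore
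\[
\P(H^c,\ O\ne O')\le e^{-10t},\qquad \P(H)\le|B_{t^2}|\theta_L(t_0)+e^{-10t}.
\]

Now compare either copy, conditioned on $H$, with an unconditioned copy from $x$. Couple them by using the same noise outside $B_{2t^2}(i)\times[0,t_0]$. Except with probability $e^{-10t}$, they agree outside $B_{3t^2}(i)$ throughout $[0,t_0]$. On that event, apply Lemma~\ref{lem:harnack} to their states at time $t_0$. Averaging over the past, and using Jensen's inequality, we get
\[
\P(O\in\cdot\mid H)=hQ+\rho,\qquad \P(O'\in\cdot\mid H)=h'Q+\rho'.
\]
Here $h,h'\ge0$ have norm at most $C_\eta$ in $L^2(Q)$, and $\rho,\rho'\ge0$ have mass at most $2e^{-10t}$. Also $\P(H)\rho\le Q$ and $\P(H)\rho'\le Q'$. Consequently
\[
Q'-Q=\P(H)(h'-h)Q+\varrho,
\]
where the signed measure $\varrho$ satisfies $|\varrho|\le2(Q+Q')$ and has total mass at most $Ce^{-10t}$.

Integrate $g$ against this identity. Since $\int g^2\,d(Q+Q')=\E_x[g^2(2+g)]\le C$, the Cauchy--Schwarz inequality gives
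\[
\E_xg^2\le2C_\eta\P(H)(\E_xg^2)^{1/2}+Ce^{-5t}.
\]
As $\gamma\le1$, it follows that $\beta(t)\le e^{-\gamma(1-\eta)t+o(t)}$. So the function $b$ of Lemma~\ref{lem:gram} satisfies
\begin{equation}\label{eq:nb}
nb(t)\le n^{1-(1-\eta)(1+2\eta)+o(1)}\longrightarrow0 .
\end{equation}

Finally, take any states $x,y$ and any $f$ with $0\le f\le1$. For $z\in[0,1]$, let $Z$ have independent spins, with $Z_i=y_i$ with probability $z$ and $Z_i=x_i$ otherwise. The derivative of $\E P_tf(Z)$ in $z$ is the expectation of a sum of at most $n$ terms $\pm\nabla_mP_tf(Z)$, with moves at distinct sites. By the Cauchy--Schwarz inequality and Lemma~\ref{lem:gram},
\[
|P_tf(x)-P_tf(y)|\le\sqrt n\,\sup|\nabla P_tf|\le\sqrt{nb(t)} .
\]
By~\eqref{eq:nb}, $d_L(t)\to0$. Since $\eta$ was arbitrary, the theorem follows.
\end{proof}

\section{Conclusions}

For attractive systems, and for all systems in one dimension, rapid mixing and long-term concentration are the same property, and this property implies a cut-off with bounded window. The proofs use no prior information about the stationary measure.

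We have not settled the equivalence for non-attractive systems in dimension $d\ge2$. Theorem~\ref{thm:criterion} and Lemma~\ref{lem:E} hold there, so the only missing step is from (E) to local forgetting. The barriers of Lemma~\ref{lem:oned} would have to be closed surfaces, which are too rare. Theorem~\ref{thm:criterion} does apply whenever the grand coupling removes a single disagreement by time $t$ with failure probability $o(t^{-d-1})$, uniformly in $L$ and the initial state.

Two further parts of the problems in~\cite{L08} are not resolved here. We prove that rapid mixing gives normal concentration for functions that are Lipschitz in the Hamming distance, but our converse uses the larger class of functions in Definition~\ref{def:conc}. We also do not know whether a cut-off with bounded window forces rapid mixing.

\end{document}
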